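\documentclass[a4paper,11pt]{article}
\usepackage[margin=25mm]{geometry}
\usepackage{amsmath,amssymb,amsthm,esint}
\theoremstyle{plain}
\newtheorem{thm}{Theorem}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\theoremstyle{definition}
\newtheorem{dfn}[thm]{Definition}
\newtheorem{remark}[thm]{Remark}
\numberwithin{equation}{section}
\allowdisplaybreaks
\newcommand{\bu}{{\mathbf u}}
\newcommand{\bv}{{\mathbf v}}
\newcommand{\bw}{{\mathbf w}}
\newcommand{\bc}{{\mathbf c}}
\newcommand{\bj}{{\mathbf j}}
\newcommand{\bg}{{\mathbf g}}
\newcommand{\bz}{{\mathbf z}}
\newcommand{\bl}{{\mathbf l}}
\newcommand{\bff}{{\mathbf f}}
\newcommand{\bF}{{\mathbf F}}
\newcommand{\bS}{{\mathbf S}}
\newcommand{\bI}{{\mathbf I}}
\newcommand{\BR}{{\mathbb R}}
\newcommand{\BA}{{\mathbb A}}
\newcommand{\BP}{{\mathbb P}}
\newcommand{\CB}{{\mathcal B}}
\newcommand{\CC}{{\mathcal C}}
\newcommand{\CD}{{\mathcal D}}
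\newcommand{\CE}{{\mathcal E}}
\newcommand{\CG}{{\mathcal G}}
\newcommand{\CH}{{\mathcal H}}
\newcommand{\CL}{{\mathcal L}}
\newcommand{\CN}{{\mathcal N}}
\newcommand{\CO}{{\mathcal O}}
\newcommand{\CR}{{\mathcal R}}
\newcommand{\CT}{{\mathcal T}}
\newcommand{\sT}{{\mathsf T}}
\newcommand{\fp}{{\mathfrak p}}
\newcommand{\fm}{{\mathfrak m}}
\newcommand{\fe}{{\mathfrak e}}
\newcommand{\pd}{\partial}
\newcommand{\one}{{\mathbf 1}}
\DeclareMathOperator{\dv}{div}

\begin{document}
\title{Global existence and almost everywhere regularity\\ for compressible multicomponent mixture flow}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We study the compressible Navier--Stokes equations coupled with the Maxwell--Stefan relations in a bounded three-dimensional domain, for any number of species with arbitrary molar masses. The viscosities are constant, the diffusion law is not modified near vacuum, and the pressure is the Boyle pressure plus $\rho^\gamma$ with $\gamma>3$. We prove the global existence of weak solutions for large data. The proof rests on a partial regularity theorem which appears to be new even for a single gas. For every suitable weak solution there is an open subset of space-time, containing the whole mass at every time, in which the density is locally bounded from above and below and the velocity is H\"older continuous. For the isentropic equations with smooth data the solution is $C^\infty$ in this set. The main tool is a De Giorgi iteration in thin tubes around particle trajectories.
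\end{abstract}

\section{Introduction}

The motion of a compressible gas mixture is governed by one momentum balance, written for the barycentric velocity, and by one mass balance for each species. The species act on the flow through the pressure, and their motion relative to the flow is given by the Maxwell--Stefan relations.

We consider an isothermal, non-reacting mixture of $n$ species in a bounded $C^3$ domain $\Omega\subset\BR^3$. The equations are
\begin{equation}\label{sys}
\left\{\begin{aligned}
\pd_t\rho+\dv(\rho\bu)&=0&&\text{in }(0,\infty)\times\Omega,\\
\pd_t(\rho\bu)+\dv(\rho\bu\otimes\bu)-\dv\bS+\nabla\fp&=0&&\text{in }(0,\infty)\times\Omega,\\
\pd_t\rho_i+\dv(\rho_i\bu+\bF_i)&=0&&\text{in }(0,\infty)\times\Omega.
\end{aligned}\right.
\end{equation}
Here $\rho_i$ are the partial densities, $\rho=\sum_i\rho_i$, $\bu$ is the velocity and $\bF_i$ are the diffusion fluxes. The Newtonian viscous force is $\CL\bu=\mu\Delta\bu+\nu\nabla\dv\bu$ with constants $\mu,\nu>0$. We write it as $\dv\bS$ with $\bS=\bS(\bu)=\mu\nabla\bu+\nu\dv\bu\,\bI$. The boundary and initial conditions are
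\begin{equation}\label{icbc}
\bu=0,\quad \bF_i\cdot\mathbf n=0\quad\text{on }\pd\Omega,\qquad (\rho_i,\bu)|_{t=0}=(\rho_{i0},\bu_0).
\end{equation}
The pressure consists of an elastic part and of the Boyle pressure,
\begin{equation}\label{press}
\fp=\rho^\gamma+\pi,\qquad \pi=\sum_i\fp_i,\qquad \fp_i=\frac{\rho_i}{m_i},
\end{equation}
where the molar masses $m_i>0$ are arbitrary. With the mass fractions $Y_i=\rho_i/\rho$, the Maxwell--Stefan relations read
\begin{equation}\label{MS}
\nabla\fp_i-Y_i\nabla\pi=-\sum_j k_{ij}(Y)(\rho_j\bF_i-\rho_i\bF_j),\qquad \sum_i\bF_i=0 .
\end{equation}
The functions $k_{ij}=k_{ji}$ are smooth and positive on the closed simplex. Constant $k_{ij}$ correspond to the kinetic theory of dilute gases \cite{VG}. For $n=2$, the choice $k_{12}=Y_1/m_1+Y_2/m_2$ gives the flux considered by Piasecki, Shibata and Zatorska \cite{PSZ}.

Strong solutions of such systems exist for short times or near equilibrium. Giovangigli \cite{VG} treated the Cauchy problem. For two components, local well-posedness and global well-posedness for small data in bounded domains were shown in \cite{PSZ}; see \cite{PSZ2,BD} for more components. Without the momentum equation more is known for large data. We mention the weak solutions of J\"ungel and Stelzer \cite{JS} and the recent global strong solutions of Bothe \cite{B1,B2}.

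For the coupled system with large data, the existence theorems known to us avoid at least one feature of \eqref{sys}--\eqref{MS}. Feireisl, Petzeltov\'a and Trivisa \cite{FPT} use the Fick law. Zatorska \cite{EZ}, Mucha, Pokorn\'y and Zatorska \cite{MPZ} and Xi and Xie \cite{XX} use viscosities of Bresch--Desjardins type, which give a bound for the density gradient. Dreyer, Druet, Gajewski and Guhlke \cite{DDGG} allow constant viscosities but require a non-degenerate mobility matrix. The closest result is due to Druet \cite{Druet}. It treats Maxwell--Stefan fluxes, with a superlinear pressure, under an additional condition on the diffusivities at low pressure.

The difficulty is already visible for two species with $m_1<m_2$. Let $h=m_2^{-1}\log\rho_2-m_1^{-1}\log\rho_1$ be the entropic variable of \cite{PSZ}. The entropy production is comparable to $Y_1Y_2|\nabla h|^2$, and for bounded $h$ we have $Y_2\sim\rho^{m_2/m_1-1}$ as $\rho\to0$. Thus $h$ can jump across a thin layer of very low density at almost no cost. Such layers act as insulating membranes. They are invisible in every $L_p$ norm with $p<\infty$, and the energy does not exclude them. We therefore look for lower bounds of the density on open sets.

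This is a question of partial regularity. For incompressible flows such a theory goes back to Scheffer \cite{Sch} and to Caffarelli, Kohn and Nirenberg \cite{CKN}, and Robinson and Sadowski \cite{RS} showed that almost every trajectory avoids the singular set. For a single compressible gas, weak solutions were constructed by Lions \cite{Lions} and by Feireisl, Novotn\'y and Petzeltov\'a \cite{FNP}; see \cite{HPZ} for recent progress. Solutions with bounded density exist for small energy \cite{Hoff}. We are not aware of a space-time partial regularity theorem for large solutions.

The purpose of this work is to prove such a theorem and to deduce from it the global existence for \eqref{sys}--\eqref{MS}. A small scaled energy in one cylinder gives no lower bound for the density, because vacuum is transported. We therefore follow a particle from the initial time and work in a long thin tube around its path. If the density leaves a given range only on a sparse subset of the tube, then the velocity is H\"older continuous down to a very small scale. The effective viscous flux then shows that, in a slightly smaller tube and for a slightly larger range, the exceptional set is much sparser. Iteration removes it.

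Several ingredients are borrowed. The decay lemma is proved by compactness, as in Lin \cite{Lin}. De Giorgi's method and cylinders that follow the flow were used for incompressible fluids by Vasseur \cite{V1,V2}. The stopping argument is in the spirit of Caffarelli and Peral \cite{CP}. The transport equation for $(\mu+\nu)\log\rho+\Delta^{-1}\dv(\rho\bu)$ and its commutator come from Lions \cite{Lions} and Desjardins \cite{Des}. The variables of the next section are a form of those used in \cite{VG,DDGG,Druet}.

\section{Normal variables and main results}

The density of a weak solution has no gradient, so we first eliminate $\nabla\rho$ from \eqref{MS}. Let $\Sigma=\{\xi\in[0,1]^n\mid\sum_i\xi_i=1\}$. For $\rho>0$ and $\xi\in\Sigma$ let $\lambda$ be the unique real number with $\sum_i\xi_ie^{m_i\lambda}=\rho$, and set
$$\Phi_i(\rho,\xi)=\xi_ie^{m_i\lambda},\qquad \Phi(0,\xi)=0 .$$
Then $\Phi$ is a smooth bijection of $(0,\infty)\times\Sigma$ onto $[0,\infty)^n\setminus\{0\}$. If $\rho_i=\Phi_i(\rho,\xi)$, the terms with $\nabla\lambda$ cancel and
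$$\nabla\fp_i-Y_i\nabla\pi=\frac{e^{m_i\lambda}}{m_i}\nabla\xi_i-Y_i\sum_j\frac{e^{m_j\lambda}}{m_j}\nabla\xi_j .$$
If this vanishes for all $i$, then $\nabla\xi_i=m_i\xi_i\mathbf a$ for one vector $\mathbf a$, and $\sum_i\nabla\xi_i=0$ gives $\nabla\xi=0$. For $\sum_i\bF_i=0$ define the entropy production
$$\CD(Y,\bF)=\frac12\sum_{Y_i,Y_j>0}k_{ij}Y_iY_j\Bigl|\frac{\bF_i}{Y_i}-\frac{\bF_j}{Y_j}\Bigr|^2 ,$$
with $\CD=\infty$ if $\bF_i\neq0=Y_i$ for some $i$. It is lower semicontinuous, convex in $\bF$, and $\CD\ge c|\bF|^2$. If the right side of \eqref{MS} vanishes, then $\bF_i=0$ whenever $Y_i=0$, and multiplication by $\bF_i/\rho_i$ gives $\CD=0$. Hence \eqref{MS} is equivalent to
\begin{equation}\label{flux}
\bF=-\BA(\rho,\xi)\nabla\xi ,
\end{equation}
where $\BA$ is smooth on $(0,\infty)\times\Sigma$ and invertible on vectors with zero sum. For smooth positive densities, $-\sum_i\bF_i\cdot\nabla(m_i^{-1}\log\rho_i)=\CD(Y,\bF)$.

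Throughout the paper we assume that
\begin{equation}\label{data}
\gamma>3,\qquad \log\rho_0\in L_\infty(\Omega),\qquad \bu_0\in W^{1,\infty}(\Omega),\qquad \bu_0|_{\pd\Omega}=0 .
\end{equation}
The regularity theorem concerns only the first two equations of \eqref{sys}. In it, $\pi$ is any measurable function bounded by a multiple of $\rho$. Let $e=\frac12\rho|\bu|^2+\frac1{\gamma-1}\rho^\gamma$. For a cylinder $Q=I\times B$, with $I$ an open interval and $B\subset\Omega$ an open ball, we denote the vacuum fraction by
$$\varpi(Q)=\sup_{t\in I,\ t\ge0}|\{x\in B\mid\rho(t,x)=0\}|/|B| ,$$
and we put $\varpi(Q)=0$ if $I\subset(-\infty,0)$.

\begin{dfn}\label{def:suit}
Let $A\ge1$. A triple $(\rho,\bu,\pi)$ with $\rho\ge0$ and $|\pi|\le A\rho$ is a \emph{suitable weak solution} if there are a Radon measure $\fm\ge0$ and a vector Radon measure $\bj$ on $[0,\infty)\times\Omega$ such that the following conditions hold.
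\begin{itemize}
\item[(1)] For every $T>0$,
$$\CN_T=\|e\|_{L_\infty(0,T;L_1)}+\|\bu\|_{L_2(0,T;H^1_0)}+\|\rho^\gamma\|_{L_{4/3}((0,T)\times\Omega)}+\fm([0,T]\times\Omega)<\infty .$$
\item[(2)] The first two equations of \eqref{sys} hold with $\fp=\rho^\gamma+\pi$ and the data $(\rho_0,\rho_0\bu_0)$, for test functions in $C_0^\infty([0,\infty)\times\overline\Omega)$ and $C_0^\infty([0,\infty)\times\Omega)$ respectively.
\item[(3)] For nonnegative test functions in $C_0^\infty([0,\infty)\times\Omega)$, with the initial value of $e$ given by the data,
\begin{equation}\label{lei}
\pd_te+\dv\bigl((e+\fp)\bu-\bu\bS+\bj\bigr)+\bS:\nabla\bu+\fm\le\pi\dv\bu .
\end{equation}
\item[(4)] For every cylinder $Q=I\times B_s$ with $\varpi(Q)<1/2$,
\begin{equation}\label{defect}
|\bj|(Q)\le As\,\varpi(Q)^{1/3}\,\fm(Q).
\end{equation}
\end{itemize}
\end{dfn}

The flux in \eqref{lei} is integrable, because $\rho\bu\in L_\infty L_{3/2}$ and $\rho^\gamma\in L_2L_{6/5}$. The usual local energy inequality is the case $\fm=0$, $\bj=0$. We allow the two measures because approximate velocities need not converge strongly in vacuum.

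Our first result is the almost everywhere regularity, understood with respect to the mass.

\begin{thm}\label{thm:reg}
Assume \eqref{data} and let $(\rho,\bu,\pi)$ be a suitable weak solution. Then there is an open set $\CO\subset(0,\infty)\times\Omega$ with the following properties.
\begin{itemize}
\item[\rm(1)] For every $t>0$ we have $\rho(t,x)=0$ for a.e.\ $x$ such that $(t,x)\notin\CO$.
\item[\rm(2)] In $\CO$, the function $\log\rho$ is locally bounded and $\bu$ is locally H\"older continuous.
\item[\rm(3)] If $\pi=0$ and $\rho_0,\bu_0\in C^\infty(\Omega)$, then $\rho,\bu\in C^\infty(\CO)$.
\end{itemize}
\end{thm}

The second result is the global existence for the mixture. Let $\CH=\sum_im_i^{-1}\rho_i(\log\rho_i-1)$.

\begin{thm}\label{thm:ex}
Let $\rho_{i0}\ge0$ be measurable, let $\rho_0=\sum_i\rho_{i0}$, and assume \eqref{data}. Then there are $\rho_i\ge0$, $\bu$, fluxes $\bF_i\in L_2((0,\infty)\times\Omega)$ with $\sum_i\bF_i=0$, and an open set $\CO$, with the following properties.
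\begin{itemize}
\item[\rm(1)] With $\pi$ given by \eqref{press}, $(\rho,\bu,\pi)$ is a suitable weak solution. The species equations hold with the data $\rho_{i0}$ for test functions in $C_0^\infty([0,\infty)\times\overline\Omega)$.
\item[\rm(2)] The set $\CO$ has properties {\rm(1)} and {\rm(2)} of Theorem \ref{thm:reg}. Moreover, $\nabla\xi\in L_{2,\rm loc}(\CO)$, and the Maxwell--Stefan relations \eqref{flux} hold a.e.\ in $\CO$.
\item[\rm(3)] For a.e.\ $t>0$,
$$\int_\Omega(e+\CH)(t)+\int_0^t\!\!\int_\Omega\bigl(\bS:\nabla\bu+\one_\CO\,\CD(Y,\bF)\bigr)\le\int_\Omega(e+\CH)(0).$$
\end{itemize}
\end{thm}

\begin{remark}
(1) No smallness is assumed, and individual species may be absent from parts of $\Omega$. If the species are omitted, our construction gives suitable weak solutions with $\pi=0$. Thus the isentropic Navier--Stokes equations with $\gamma>3$ and smooth data satisfying \eqref{data} have a global weak solution which is smooth outside a closed set carrying no mass.

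(2) We do not exclude cavitation, so the complement of $\CO$ might have positive Lebesgue measure. Almost every point of it is a vacuum point, where \eqref{MS} is void. No constitutive relation is asserted across this set, and we do not claim uniqueness.

(3) The condition $\gamma>3$ makes the energy flux equi-integrable. The pure Boyle law of \cite{PSZ} is not covered. It contains the three-dimensional isothermal Navier--Stokes equations, for which the existence of large weak solutions is, as far as we know, open.
\end{remark}

In Sect.~\ref{sec:reg} we state an estimate in tubes and derive Theorem \ref{thm:reg} from it. Theorem \ref{thm:ex} is proved in Sect.~\ref{sec:ex}. Section \ref{sec:loc} contains a decay estimate in parabolic cylinders, which we use in Sect.~\ref{sec:tube} to prove the estimate in tubes.

\begin{center}{\bf Notation}\end{center}

We write $\bar\nu=\mu+\nu$, $D_t=\pd_t+\bu\cdot\nabla$ and $Q_s(t,x)=(t-s^2,t+s^2)\times B_s(x)$. For a curve $X$ we set
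$$\CT(J,R)=\{(t,x)\mid t\in J,\ |x-X(t)|<R\}.$$
The symbol $\fint$ denotes an average. The norm $\|\cdot\|_{p,q;Q}$ is that of $L_p$ in time with values in $L_q$, \emph{both taken with respect to normalized measure}. We write $\|\cdot\|_p$ if $p=q$ or if the time is fixed. The operators $\Delta^{-1}$ and $\CR_{ij}=\pd_i\pd_j\Delta^{-1}$ act on $\BR^3$.

The Bogovskii operator $\CB$ of a ball or of $\Omega$ is a right inverse of $\dv$. For $1<p<\infty$ it maps functions in $L_p$ with zero mean boundedly into $W^{1,p}_0$, and $\|\CB\dv\bg\|_p\le C\|\bg\|_p$ if $\bg\cdot\mathbf n=0$ \cite[Theorem 10.11]{FN}. Since $\rho\in L_4$ and $\nabla\bu\in L_2$, the continuity equation for the zero extensions is renormalized and $\rho\in C([0,T];L_1)$ \cite{DL}. All constants may depend on $\gamma$, $\mu$ and $\nu$.

\section{Almost everywhere regularity -- proof of Theorem \ref{thm:reg}}\label{sec:reg}

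To avoid an initial layer, we extend the solution to $-2\le t<0$. There we put $\bu=\bu_0$, $\fm=0$, $\bj=0$, and let $\rho$ solve the continuity equation with $\rho(0)=\rho_0$. Then $|\log\rho|\le\ell_0$ for $t\le0$, with $\ell_0$ determined by \eqref{data}. Set
$$\Pi=\pi\bI,\quad\bff=0\quad(t>0),\qquad\qquad\Pi=\bS-\rho^\gamma\bI,\quad\bff=\rho\,\bu_0\cdot\nabla\bu_0\quad(t<0).$$
After enlarging $A$ we have $|\Pi|\le A(1+\rho)$ and $|\bff|\le A$. For a constant vector $\bc$ and $\bw=\bu-\bc$ we have, in $(-2,\infty)\times\Omega$,
\begin{equation}\label{mom}
\pd_t(\rho\bw)+\dv(\rho\bw\otimes\bu+\rho^\gamma\bI+\Pi-\bS)=\bff .
\end{equation}
For $k\ge0$ let
$$P_k(\rho)=\rho\int_0^\rho(y^\gamma-k)_+\,y^{-2}\,dy\le\rho^\gamma\one_{\{\rho^\gamma>k\}},\qquad e_k=\tfrac12\rho|\bw|^2+P_k(\rho).$$
We combine \eqref{lei} with the balances of mass and momentum and with the renormalized equation for $P_0-P_k$. This gives
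\begin{equation}\label{leik}
\pd_te_k+\dv\bigl(e_k\bu+\rho^\gamma\bw+\bw(\Pi-\bS)+\bj\bigr)+\bS:\nabla\bu+\fm\le\bigl(\min(\rho^\gamma,k)\bI+\Pi\bigr):\nabla\bu+\bff\cdot\bw .
\end{equation}

The next theorem is the main estimate of the paper.

\begin{thm}\label{thm:tube}
There is $C_0$, depending only on $A$, with the following property. For all $\ell_*,\Lambda\ge1$ there are $\tau_0,R_0\in(0,1)$ and $C_*$, depending only on $\ell_*$, $\Lambda$ and $A$, for which the assertion below holds.

Let $0\le t_0<t_1\le t_0+\tau_0$, $0<R\le R_0$, $0\le\ell\le\ell_*$ and $J=(t_0-R^2,t_1+R^2)$. Let $X$ be an absolutely continuous curve with $B_R(X(t))\subset\Omega$ for $t\in J$, and set
$$a(t)^2=1+\fint_{B_R(X(t))}\bigl(|\nabla\bu|^2+R^{-2}|\bu-\dot X(t)|^2+\rho^{4\gamma/3}\bigr)\,dx .$$
Assume that
\begin{gather}
\int_J(a^2+|\dot X|^3)\,dt+R^{-3}\fm(\CT(J,R))\le\Lambda,\label{h1}\\
|\log\rho|\le\ell,\quad|\bu|\le R^{-3/4}\quad\text{a.e.\ in }\CT((t_0-R^2,t_0),R).\label{h2}
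\end{gather}
Then, a.e.\ in $\CT((t_0,t_1),R/200)$,
\begin{equation}\label{concl}
|\log\rho|\le\ell+C_0\int_Ja^{3/2}\,dt+C_*R^{1/10},\qquad|\bu|\le R^{-3/4}.
\end{equation}
Moreover, $\inf_\bc\fint_{Q_s}|\bu-\bc|^2\le C_*(s/R)^{1/2}$ for every $Q_s$ with center in this tube and $s\le R/200$.
\end{thm}

It is essential that $C_0$ does not depend on $\ell_*$. The proof is given in Sect.~\ref{sec:tube}. We now show that the hypotheses hold along most trajectories.

\subsection{Choice of trajectories}

Fix $T>0$ and let $M=\int_\Omega\rho_0$. We use the superposition principle \cite[Theorem 8.2.1]{AGS}. Since $\iint\rho|\bu|^2<\infty$, there is a probability measure $\BP$ on absolutely continuous curves $X:[-2,T+2]\to\BR^3$ such that $\dot X=\bu(t,X)$ for a.e.\ $t$, and $X(t)$ has the law $M^{-1}\rho(t)\,dx$ for every $t$.

\begin{prop}\label{prop:traj}
For every $\eta\in(0,1)$ there are $d,\ell_*,\Lambda>0$ and a set $\CG$ of curves with $\BP(\CG)\ge1-\eta$ such that the following holds for $X\in\CG$. We have $\int_0^T|\dot X|^3\le\Lambda$, and the tube $\CT((-1,T),d)$ lies in $\BR\times\Omega$. In this tube $|\log\rho|\le\ell_*$, and $\bu$ is bounded and, for $t>0$, locally H\"older continuous. The constants $d,\ell_*,\Lambda$ depend only on $\eta$, $T$, $A$, $\Omega$, the bounds in \eqref{data} and an upper bound for $\CN_{T+2}$.
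\end{prop}

\begin{proof}
By Hardy's inequality, $\iint\rho|\bu|/{\rm dist}(x,\pd\Omega)\le C$. Hence the expected variation of $\log{\rm dist}(X(t),\pd\Omega)$ is bounded.

Let $\rho_h$ be a mollification of $\rho$ in space. Then $D_t\rho_h=-\rho_h\dv\bu+r_h$, where $r_h\to0$ in $L_{4/3}$ by the commutator lemma of \cite{DL}. Therefore
$$\int\sup_t\log\bigl(1+\rho_h(t,X(t))\bigr)\,d\BP\le C+M^{-1}\iint\rho\,(|\dv\bu|+|r_h|).$$
By Fatou's lemma, the expectation of ${\rm ess\,sup}_t\log(1+\rho(t,X(t)))$ is bounded. So there are $d_1,L_1>0$ and a set $\CG_1$ with $\BP(\CG_1)\ge1-\eta/2$ on which ${\rm dist}(X(t),\pd\Omega)\ge d_1$ for all $t$ and $\rho(t,X(t))\le L_1$ for a.e.\ $t$. The law of $X(t)$ under the restriction of $\BP$ to $\CG_1$ has density at most $L_1/M$ for a.e.\ $t$, and by continuity for every $t$.

Let $\tau\le1$ and $R\le\min(d_1,\tau^{1/2})$. For $0\le k\le T/\tau$ put
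$$R_k=200^{-k}R,\qquad J_k=(k\tau-R_k^2,(k+1)\tau+R_k^2),$$
and let $a_k$ be the function $a$ with radius $R_k$. The intervals $J_k$ overlap at most three times. By Fubini's theorem and the inequality $\int|\bu(x+y)-\bu(x)|^2dx\le|y|^2\int|\nabla\bu|^2dx$,
$$\int_{\CG_1}\sum_k\Bigl(\int_{J_k}(a_k^2+|\dot X|^3)\,dt+R_k^{-3}\fm(\CT(J_k,R_k))\Bigr)d\BP\le C .$$
We have also used $\iint\rho|\bu|^3\le C$. The constant $C\ge1$ does not depend on $\tau$ or $R$. Put $\Lambda=2C/\eta$, and let $\CG$ be the subset of $\CG_1$ on which the sum is at most $\Lambda$.

Now choose $\ell_*=\ell_0+C_0\Lambda+1$ and $\tau=\tau_0(\ell_*,\Lambda,A)$. Then choose $R\le R_0$ so small that $C_*\sum_kR_k^{1/10}\le1$ and $|\bu_0|\le R^{-3/4}$. For $X\in\CG$ we apply Theorem \ref{thm:tube} successively on the intervals $(k\tau,(k+1)\tau)$ with the radii $R_k$. The conclusion \eqref{concl} of one step gives \eqref{h2} for the next. Since $a_k^{3/2}\le a_k^2$, the bound for $|\log\rho|$ never exceeds $\ell_*$. The H\"older continuity follows from Campanato's criterion.
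\end{proof}

Let $\CO$ be the union of the tubes $\CT((0,T),d)$ over all $X\in\CG$ and $T=1/\eta=2,3,\dots$ It is open and has property (2). For $t<T$ its section at time $t$ carries at least the mass $M\BP(\CG)\ge(1-\eta)M$. This proves (1).

\subsection{Smoothness in the isentropic case}

Let $\pi=0$ and let the data be smooth. To prove (3) it suffices to show that the solution is smooth near the graph of each $X\in\CG$ over $(0,T)$. Indeed, we may then use these neighborhoods in place of the tubes. All statements below are local in $\CT((-1,T),d)$, where $\rho$, $1/\rho$ and $\bu$ are bounded.

Let $\chi(x)$ be a cut-off function equal to one near a given point. Put $\bz=\bar\nu^{-1}\nabla\Delta^{-1}(\chi\rho^\gamma)$ and $\bv=\bu-\bz$. Near this point
\begin{gather}
\pd_t(\rho\bv)+\dv(\rho\bv\otimes\bu)-\CL\bv=\bg:=\bg_0-\rho D_t\bz,\label{veq}\\
\bar\nu\,\pd_t\bz=\nabla\Delta^{-1}\bigl(-\dv(\chi\rho^\gamma\bu)+\rho^\gamma\bu\cdot\nabla\chi-(\gamma-1)\chi\rho^\gamma\dv\bu\bigr).\label{zeq}
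\end{gather}
Here $\bg_0=0$ for $t>0$, and all spatial derivatives of $\bg_0$ are locally bounded. In particular $\bg\in L_2$.

\emph{Step 1.} In a cylinder, the initial-Dirichlet problem for $\rho D_t-\CL$ with zero data and right side in $L_2$ has a solution with $\pd_t\bv,\nabla^2\bv\in L_2$. This follows from multiplication by $\pd_t\bv$ and the method of continuity. The same is true for the backward problem for $\rho D_t+\CL$, so weak solutions are unique by duality. We apply this to $\bv$ times a cut-off function and obtain $\pd_t\bv,\nabla^2\bv\in L_2$. Then $\dv\bu\in L_\infty L_2$, and \eqref{zeq} gives $\bg\in L_6$.

\emph{Step 2.} We claim that there are $\theta,\eta\in(0,1)$ and $C$ with the following property. Suppose that $\bl(x)$ is affine and
$$\|\bv-\bl\|_{2;Q_s}\le sE,\qquad s\le\eta,\qquad s^{1/6}\|\bg\|_{L_6}+s|\nabla\bl|\le\eta E .$$
Then $\|\bv-\bl'\|_{2;Q_{\theta s}}\le\theta^{8/7}sE$ for an affine $\bl'$ with $|\nabla\bl'-\nabla\bl|\le CE$.

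Indeed, take a sequence with $\eta\to0$ and rescale $(\bv-\bl)/(sE)$ to $Q_1$. The drift tends to zero uniformly and the right side tends to zero in $L_2$. By the interior energy estimate and Step 1, a subsequence converges in $L_{2,\rm loc}$. By the continuity equation, the weak limit $\bar\rho$ of the densities does not depend on time. The limit function thus solves $\bar\rho(x)\pd_t\bv=\CL\bv$. By Lemma \ref{lem:lin} below it differs from an affine function by at most $C\theta^{3/2}$ in $Q_\theta$. The claim follows if $\theta$ is small.

Iterating the claim, we find that $\nabla\bv$ is H\"older continuous. Hence so is $G=\bar\nu\dv\bu-\rho^\gamma=\bar\nu\dv\bv$, and $\bu=\bv+\bz$ is log-Lipschitz in $x$ with bounded divergence.

\emph{Step 3.} The flow of $\bu$ starting near $X(-1/2)$ at time $-1/2$ is therefore well defined on compact time intervals, and it is H\"older continuous together with its inverse. Along almost every trajectory \cite{DL},
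\begin{equation}\label{ode}
\bar\nu D_t\log\rho+\rho^\gamma=-G .
\end{equation}
Since $\rho(-1/2)$ is smooth, $\rho$ is H\"older continuous in a flow-invariant neighborhood of the graph of $X$. Consequently $\bz$ and $\bu$ are Lipschitz in $x$ there.

Suppose that $\rho\in L_\infty W^{k,q}$ and $\bu\in L_qW^{k+1,q}$ for all $q<\infty$. This is true for $k=0$. Then $\bg\in L_qW^{k,q}$ by \eqref{zeq}. We apply the interior $L_q$ estimates for parabolic systems with continuous coefficients \cite[Chapter VII]{LSU} to $\rho D_t\bv-\CL\bv=\bg$ and to its spatial derivatives. They give $\bv\in L_qW^{k+2,q}$. So $G\in L_qW^{k+1,q}$, and differentiation of \eqref{ode} gives $\rho\in L_\infty W^{k+1,q}$. Then $\bu=\bv+\bz\in L_qW^{k+2,q}$, which closes the induction. For $t>0$ the time derivatives are obtained from the equations. This completes the proof of Theorem \ref{thm:reg}.

\section{Global existence -- proof of Theorem \ref{thm:ex}}\label{sec:ex}

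We work on an arbitrary interval $(0,T)$ and pass to diagonal subsequences without further mention.

\subsection{The approximate problem}

Let $\beta=2\gamma+4$ and $\varepsilon,\kappa,\delta\in(0,1)$. Let $\chi_\delta\in C_0^\infty((0,\infty))$ satisfy $0\le\chi_\delta\le1$ and $\chi_\delta=1$ on $[\delta,1/\delta]$. We consider
\begin{equation}\label{app}
\left\{\begin{aligned}
&\pd_t\rho_i+\dv(\rho_i\bu+\bF_i)=\delta\Delta\xi_i+\varepsilon\Delta\rho_i,\qquad\bF=-\chi_\delta(\rho)\BA(\rho,\xi)\nabla\xi,\\
&\pd_t(\rho\bu)+\dv(\rho\bu\otimes\bu)-\dv\bS+\nabla\fp+\kappa|\bu|^{\beta-2}\bu=\varepsilon\Delta(\rho\bu),
\end{aligned}\right.
\end{equation}
with $\rho_i=\Phi_i(\rho,\xi)$ and with no-flux and no-slip conditions. The initial densities are replaced by smooth positive functions which are constant near $\pd\Omega$. They are chosen to converge a.e.\ as $\varepsilon\to0$, with $\log\rho_0$ uniformly bounded.

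We use the Galerkin scheme of \cite[Sect.~2]{FNP} together with entropic variables, as in \cite{DDGG}. The total density solves $\pd_t\rho+\dv(\rho\bu)=\varepsilon\Delta\rho$ exactly. The velocity lies in the span of $N$ Dirichlet eigenfunctions. The variables
$$h_i=m_i^{-1}\log\rho_i-m_n^{-1}\log\rho_n,\qquad i<n,$$
lie in the span of $N$ Neumann eigenfunctions. They depend only on $\xi$ and parametrize the interior of $\Sigma$, so the $\rho_i$ are positive and their sum is $\rho$. We add $N^{-1}\pd_th_i$ to the left side of the $i$-th equation, $i<n$. For fixed $\rho$ the matrix $(\pd\rho_i/\pd h_j)_{i,j<n}$ is the inverse Hessian of $\CH$ on $\{\sum\rho_i=\rho\}$, and so it is positive definite. Thus $h$ solves an ordinary differential system, and the fixed point argument of \cite{FNP} gives a local solution.

We test the equations for $\rho\bu$, $\rho_i$ and $\rho$ with $\bu$, $h_i$ and $m_n^{-1}\log\rho_n+P_0'(\rho)-|\bu|^2/2$. The result is
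\begin{multline}\label{energy}
\frac d{dt}\int_\Omega\Bigl(e+\CH+\frac{|h|^2}{2N}\Bigr)+\int_\Omega\Bigl(\bS:\nabla\bu+\CD(Y,\bF)+\kappa|\bu|^\beta+\delta\sum_i\frac{|\nabla\xi_i|^2}{m_i\xi_i}\Bigr)\\
+\varepsilon\int_\Omega\Bigl(\rho|\nabla\bu|^2+\gamma\rho^{\gamma-2}|\nabla\rho|^2+\sum_i\frac{|\nabla\rho_i|^2}{m_i\rho_i}\Bigr)\le0 .
\end{multline}
Hence the Galerkin solution is global.

Since $\bu$ is bounded in $L_\beta$ and $\beta>5$, linear parabolic theory bounds $\rho$ in $L_\infty$ and $\nabla\rho$ in $L_\beta$, and then $\pd_t\rho$ and $\Delta\rho$ in $L_2$. Testing with $1/\rho$ bounds $\log\rho$ in $L_\infty L_1$. These bounds are independent of $N$. By \eqref{energy}, $\nabla\rho_i$ is bounded in $L_2$ and $h/N\to0$ in $L_\infty L_2$. So the Aubin--Lions argument gives the a.e.\ convergence of $\rho_i$ and $\sqrt\rho\,\bu$. The limit density is positive a.e., and hence $\xi$ and $\bu$ converge a.e.\ as well. We obtain a weak solution of \eqref{app} which satisfies the integrated form of \eqref{energy} without the term $|h|^2$.

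This solution is regular enough to test the mollified momentum equation with $\varphi$ times the mollified velocity. The commutators vanish by Friedrichs' lemma, because $\pd_t\rho\in L_2$ and $\bu\in L_\beta$. Dropping nonnegative terms, we get
\begin{equation}\label{leiapp}
\pd_te+\dv((e+\fp)\bu-\bu\bS)+\bS:\nabla\bu\le\pi\dv\bu+\varepsilon\Delta e .
\end{equation}
The initial value of $e$ is attained, by \eqref{energy} and weak lower semicontinuity.

We let $\varepsilon\to0$, $\kappa\to0$ and $\delta\to0$, in this order. By \eqref{energy}, $\varepsilon^{1/2}\nabla\rho$ is bounded in $L_2$ and $\varepsilon\nabla(\rho\bu)\to0$ in $L_1L_{3/2}$. The friction term has norm $O(\kappa^{1/\beta})$ in $L_{\beta/(\beta-1)}$. In the first limit we keep its weak limit as a force with this bound; there is no need to identify it.

The pressure estimates are those of \cite{FNP,Lions}. In the first limit, the test function $\CB(\rho-\fint\rho)$ bounds $\rho$ in $L_{\gamma+1}$. This function is bounded in $L_\infty W^{1,\gamma}$, which controls the two additional terms in \eqref{app}. In the other two limits we use $\CB(\rho^\vartheta-\fint\rho^\vartheta)$, where
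$$\gamma/3<\vartheta<\min(2\gamma/3-1,\gamma/2)$$
and $\vartheta$ is so close to $\gamma/3$ that $W^{1,\gamma/\vartheta}\subset L_\beta$. This bounds $\rho$ in $L_{\gamma+\vartheta}$, uniformly in $\kappa$ and $\delta$. In each of the three limits it follows that
\begin{equation}\label{equi}
e,\quad e\bu,\quad\fp\bu\quad\text{are bounded in }L_p((0,T)\times\Omega)\text{ for some }p>1 .
\end{equation}
For $\rho^\gamma\bu$ we use $\beta>\gamma+1$ in the first limit, and $\gamma+\vartheta>4\gamma/3$ in the others.

\subsection{Compactness}

\begin{lem}\label{lem:comp}
Consider a sequence of solutions, indexed by $N$, in one of the three limits. Let $\rho_i$, $\bu$, $\xi$ be the weak limits. Assume that $\rho=0$ a.e.\ outside an open set $\CO$, and that $\nabla\xi^N$ is bounded in $L_{2,\rm loc}(\CO)$. Then $\rho_i^N\to\rho_i=\Phi_i(\rho,\xi)$ a.e., and $\xi^N\to\xi$ a.e.\ in $\{\rho>0\}$. Moreover, the limit satisfies \eqref{lei} and \eqref{defect}. The constant in \eqref{defect} depends only on $\mu$ and $\nu$, and the mass of $\fm$ is bounded in terms of the data.
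\end{lem}

\begin{proof}
\emph{Step 1.} Let $g$ be Lipschitz on $\Sigma$ and $b\in C_0^\infty([0,\infty))$. The spatial gradient of $g(\xi^N)$ is bounded in $L_{2,\rm loc}(\CO)$. The time derivatives of $b(\rho^N)$ and $\rho_i^N$ are bounded in $L_1$ with values in a negative Sobolev space. By \cite[Lemma 5.1]{Lions}, the weak limits of $b(\rho^N)g(\xi^N)$ and $\rho_i^Ng(\xi^N)$ in $\CO$ are the products of the weak limits. Hence, at a.e.\ point of $\CO$, the Young measure of $(\rho^N,\xi^N)$ is a product $\sigma_1\otimes\sigma_2$, and the map $\xi'\mapsto\int\Phi(y,\xi')\,d\sigma_1(y)$ is constant on the support of $\sigma_2$.

Let $\xi'\neq\xi''$. Among the indices with $\xi_i'+\xi_i''>0$ choose one that maximizes $(\xi_i''/\xi_i')^{1/m_i}\in[0,\infty]$. Then $\Phi_i(y,\xi'')>\Phi_i(y,\xi')$ for every $y>0$. Otherwise $\Phi_j(y,\xi'')\le\Phi_j(y,\xi')$ for all $j$, which is impossible for different vectors with the same sum. So $\sigma_2$ is a Dirac mass wherever $\rho>0$. Thus $\xi^N\to\xi$ in measure on $\{\rho>0\}$, while $\rho^N\to0$ in measure on $\{\rho=0\}$.

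\emph{Step 2.} Write $\pi(y,\xi)=\sum_i\Phi_i(y,\xi)/m_i$. This function is increasing in $y$, and $\pi^N-\pi(\rho^N,\xi)\to0$ in $L_2$ by Step 1. The effective viscous flux identity \cite{Lions,FNP} states that
$$\lim_N\iint\varphi\,(\fp^N-\bar\nu\dv\bu^N)\rho^N=\iint\varphi\,(\overline\fp-\bar\nu\dv\bu)\rho,\qquad\varphi\in C_0^\infty((0,T)\times\Omega),$$
where $\overline\fp$ is the weak limit of $\fp^N$. Its proof tests the momentum equation with $\varphi\nabla\Delta^{-1}\rho^N$ and does not use the form of the pressure. These test functions converge uniformly and their gradients are bounded in $L_\infty L_3$. So the friction terms converge to the corresponding term of the limit equation, and the terms with $\varepsilon$ vanish.

By monotonicity, the weak limit of $\rho^N\dv\bu^N$ is at least $\rho\dv\bu$. The renormalized equations then give
$$\limsup_N\int_\Omega(\rho^N\log\rho^N)(t_N)\le\int_\Omega(\rho\log\rho)(t)\qquad\text{whenever }t_N\to t .$$
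Since $\rho^N(t_N)\rightharpoonup\rho(t)$, strict convexity yields $\rho^N\to\rho$ in $C([0,T];L_1)$. With Step 1 this proves the convergence of $\rho_i^N$.

\emph{Step 3.} The momenta are compact in $L_2H^{-1}$. Hence $\bw^N=\bu^N-\bu$ satisfies $\rho^N|\bw^N|^2\to0$ in $L_1$. By \eqref{equi}, all terms in \eqref{leiapp} or \eqref{lei} converge, except the viscous terms and the measures. We therefore obtain \eqref{lei} with the weak-$*$ limits
$$\fm=\lim_N\bigl(\fm^N+\bS(\bw^N):\nabla\bw^N\bigr),\qquad\bj=\lim_N\bigl(\bj^N-\bw^N\bS(\bw^N)\bigr),$$
where $\fm^N=0$ and $\bj^N=0$ in the first limit. The bound for the mass of $\bS:\nabla\bu+\fm$ given by \eqref{energy} is preserved.

It remains to check \eqref{defect}. Let $\varpi(Q)<\varpi'<1/2$, and let $Q'=I'\times B'\Subset Q$ be a cylinder sufficiently close to $Q$. By the convergence in $C([0,T];L_1)$ there is $c>0$ such that $Z=\{x\in B'\mid\rho^N(t,x)<c\}$ has measure at most $\varpi'|B'|$, for all large $N$ and all $t\ge0$ in $I'$. The H\"older and Sobolev--Poincar\'e inequalities give
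$$\|\bw^N\|_{L_2(B')}\le Cs\,\varpi'^{1/3}\|\nabla\bw^N\|_{L_2(B')}+C\|\bw^N\|_{L_2(B'\setminus Z)} .$$
The last term tends to zero in $L_2(I')$. Together with \eqref{defect} for $\bj^N$, this gives $|\bj|(Q')\le As\,\varpi'^{1/3}\fm(Q)$, with the same constant $A$ in each limit. Finally we let $Q'\uparrow Q$ and $\varpi'\downarrow\varpi(Q)$.
\end{proof}

\subsection{Passage to the limit}

In the limits $\varepsilon\to0$ and $\kappa\to0$, \eqref{energy} bounds $\nabla\xi$ in $L_2$. So Lemma \ref{lem:comp} applies with $\CO=(0,\infty)\times\Omega$, and $\chi_\delta(\rho)\BA(\rho,\xi)$ converges boundedly a.e. For each $\delta$ we obtain a solution of \eqref{app} with $\varepsilon=\kappa=0$ and the original data. It is a suitable weak solution, with $A$ and $\CN_T$ bounded independently of $\delta$. The functions $\bF$ and $\delta^{1/2}\nabla\xi$ are bounded in $L_2((0,\infty)\times\Omega)$. The energy inequality holds with $\CD$ integrated over $\{\rho>0\}$, by lower semicontinuity.

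Now let $\delta=\delta_N\to0$. Here the regularity theory enters. Fix $T$ and $\eta$, and apply Proposition \ref{prop:traj} to the $N$-th solution. Let $K_N$ be the closure of the union of the graphs over $[0,T]$ of the curves in $\CG$. These curves are uniformly H\"older continuous. So there is $d'>0$, independent of $N$, such that $|\log\rho^N|\le\ell_*$ in the $d'$-neighborhood of $K_N$ in $(0,T)\times\Omega$.

A subsequence of $K_N$ converges to a compact set $K$ in the Hausdorff metric. Let $\CO_{T,\eta}$ be the open $d'/2$-neighborhood of $K$ in $(0,T)\times\Omega$. For large $N$ we have $|\log\rho^N|\le\ell_*$ in $\CO_{T,\eta}$, and for each $t\in(0,T)$ the section of this set carries at least the mass $(1-\eta)M$ of $\rho^N(t)$. Both properties pass to the weak limit. Let $\CO$ be the union of these sets over $T=1/\eta=2,3,\dots$ Then $\CO$ has property (1) of Theorem \ref{thm:reg}.

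In $\CO_{T,\eta}$ we have $\chi_{\delta_N}(\rho^N)=1$ for large $N$. The invertibility of $\BA$ gives $|\nabla\xi^N|\le C|\bF^N|$ there. Thus Lemma \ref{lem:comp} applies again. We can pass to the limit in the equations, in \eqref{flux} on $\CO$, and in the energy inequality. The limit is a suitable weak solution, and we intersect $\CO$ with the open set that Theorem \ref{thm:reg} provides for it. This completes the proof of Theorem \ref{thm:ex}.

\section{Decay estimate in parabolic cylinders}\label{sec:loc}

In this section and the next we work with a suitable weak solution, extended to $t\ge-2$ as in Sect.~\ref{sec:reg}.

\begin{dfn}
Let $s\le1$. A cylinder $Q=Q_s\subset(-2,\infty)\times\Omega$ is \emph{$(K,V,\bc)$-regular} if $s\le V\le K$, $s|\bc|\le1$, $\varpi(Q)\le1/4$ and
$$\fint_Q\bigl(|\bu-\bc|^2+s^2|\nabla\bu|^2\bigr)+\frac{s^2\fm(Q)}{|Q|}\le V^2,\qquad\bigl\|\rho^\gamma+\rho|\bu-\bc|^2\bigr\|_{\infty,1;Q}\le K .$$
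\end{dfn}

\begin{lem}\label{lem:cacc}
If $Q_s$ is $(K,V,\bc)$-regular, then, with $C$ depending only on $K$ and $A$,
$$\fint_{Q_{3s/4}}\min\bigl\{(s^2\rho^\gamma)^2,(s^2\rho^\gamma)^{4/3}\bigr\}\le Cs^2V^2,\qquad\bigl\|\rho|\bu-\bc|^2\bigr\|_{\infty,1;Q_{s/2}}\le CV^2 .$$
\end{lem}

\begin{proof}
We rescale $Q_s$ parabolically to $Q_1$ and keep the names of the functions. The velocities are multiplied by $s$, $\Pi$ by $s^2$ and $\bff$ by $s^3$. The pressure $\rho^\gamma$ becomes $q=s^2\rho^\gamma$. Put $\alpha=sV$, so that $s^2\le\alpha\le Ks$. We have $|\bc|\le1$ and
\begin{equation}\label{scaled}
\begin{gathered}
\|\nabla\bw\|_2+\|\bw\|_{2,6}+\|\rho\bw\|_2\le C\alpha,\qquad\|\rho\|_{\infty,3}\le C,\qquad\|\rho\bw\|_{\infty,3/2}\le Cs,\\
\|q\|_{\infty,1}+\|\Pi\|_2+\|\bff\|_2\le Cs^2,\qquad\fm(Q_1)+|\bj|(Q_1)\le C\alpha^2 .
\end{gathered}
\end{equation}
By interpolation, $\|\rho\bw\|_{4,12/7}\le C\alpha^{1/2}$.

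Let $b=q(1+q)^{-2/3}$. Then $b^2\le qb$, $b^4\le qb$ and $|\rho\,\pd_\rho b|\le Cb$. Choose cut-off functions $\zeta(t)$ and $\varphi(x)$ whose product equals one on $Q_{3/4}$, with $|\nabla\varphi|\le C\varphi^{1/2}$. Let $\langle\cdot\rangle$ be the average with respect to $\varphi\,dx$. We test \eqref{mom} with $\Psi=\zeta^2\CB[\varphi(b-\langle b\rangle)]$. This is justified by mollification, since $q\in L_{4/3}$. Put $P=\iint\zeta^2\varphi\,qb<\infty$.

At each time, $q\le Cs^2$ on a set carrying half of the measure $\varphi\,dx$. Moreover, $b$ increases with $q$ and $b(q/8)\le b(q)/2$. Writing the covariance as a double integral, we get $\langle qb\rangle-\langle q\rangle\langle b\rangle\ge c\langle qb\rangle-Cs^4$. Hence
$$\iint q\dv\Psi\ge cP-Cs^4 .$$
The derivative $\pd_t\Psi$ is computed from
$$\pd_t(\zeta^2\varphi b)=-\dv(\zeta^2\varphi b\,\bu)+b\,D_t(\zeta^2\varphi)+\zeta^2\varphi\,(b-\rho\,\pd_\rho b)\dv\bu .$$
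We insert $\bu=\bc+\bw$ here and in the convective term. The function $\hat b=\zeta\varphi^{1/2}b$ satisfies $\|\hat b\|_2\le CP^{1/2}$ and $\|\hat b\|_4\le CP^{1/4}$. The terms containing $\bS$, $\Pi$, $\bff$, $\bc$ or $\zeta'$ are bounded by $C\alpha\|\hat b\|_2$. Since $W^{1,4/3}\subset L_{12/5}$, the remaining terms are bounded by
$$C\|\rho\bw\|_{4,12/7}\,(\|\bw\|_{2,6}+\|\nabla\bw\|_2)\,\|\hat b\|_4 .$$
Thus $P\le C(s^4+\alpha P^{1/2}+\alpha^{3/2}P^{1/4})$, and $P\le C\alpha^2$. This is the first assertion.

Put $y^2=s^4+\iint_{Q_{3/4}}\min(q^2,q)$, so that $y\le C\alpha$. On $Q_{3/4}$ we have
$$\|q\|_{2,6/5}\le Cy+C\|q\|_{\infty,1}^{1/3}\|q\one_{\{q>1\}}\|_{4/3}^{2/3}\le C(y+s^{2/3}\alpha).$$
Let $|\bc'-\bc|\le K\alpha$ and $\bw'=\bu-\bc'$. By \eqref{scaled}, $\iint\rho|\bw'|^2|\bw|\le Cs\alpha^2$. We use \eqref{leik} with the constant $\bc'$ and with $k=\iota s^{-2}$, where $\iota\in\{0,1\}$. For $\varphi\in C_0^\infty(Q_{3/4})$ the test function $\varphi^2$ gives
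\begin{multline}\label{cacc}
\sup_t\int\varphi^2\bigl(\rho|\bw'|^2+s^2P_k\bigr)+\iint\varphi^2|\nabla\bu|^2+\int\varphi^2d\fm\\
\le C'\iint\bigl(|\pd_t\varphi^2|+|\nabla\varphi^2|+|\nabla\varphi|^2\bigr)\bigl((1+\rho)|\bw'|^2+q\one_{\{q>\iota\}}\bigr)\\
+C_{K,A,\varphi}\bigl(\alpha y+s^{2/3}\alpha^2+|\bj|({\rm supp}\,\varphi)\bigr).
\end{multline}
The constant $C'$ does not depend on $K$. For $\iota=1$ and $\bc'=\bc$ the right side is at most $C\alpha^2$. This is the second assertion.
\end{proof}

\begin{lem}\label{lem:lin}
Let $\bar\rho(x)$ be measurable with $1/L\le\bar\rho\le L$. Let $\bv$ solve $\bar\rho\,\pd_t\bv=\CL\bv$ in $Q_1$, with $\|\bv\|_2^2+\|\nabla\bv\|_2^2\le1$. Then $\bv$ and $\pd_t\bv$ are bounded in $L_\infty C^{1,1/2}$ on $Q_{1/2}$ by a constant depending only on $L$.
\end{lem}

\begin{proof}
The system is invariant under time translations, so we may mollify in time. Testing with $\varphi^2\pd_t\bv$ bounds $\pd_t\bv$ in $L_{2,\rm loc}$. Testing the equation for $\pd_t\bv$ with the same function bounds $\nabla\pd_t\bv$. By induction, all time derivatives are locally bounded in $L_2H^1\subset L_2L_6$. Elliptic regularity for $\CL$ bounds them locally in $L_2W^{2,6}$, and the assertion follows.
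\end{proof}

\begin{lem}\label{lem:decay}
For every $L>1$ there are $C_L\ge1$ and $\theta\le1/100$, with $1/\theta$ an integer, such that for every $K$ there is $\eta\in(0,1)$ with the following property. Let $Q_s$ be $(K,V,\bc)$-regular with $C_L(1+V^2)\le K$. Put $Z=\{\rho\notin[1/L,L]\}$ and assume that
\begin{equation}\label{small}
s(1+|\bc|)\le\eta,\quad s\le\eta V,\quad\fint_{Q_s}(1+\rho^\gamma)\one_Z\le\eta,\quad\fint_{Q_s}\min(s^2\rho^{2\gamma},\rho^\gamma)\one_Z\le\eta V^2 .
\end{equation}
Then every cylinder of radius $\theta s$ with center in $Q_{s/8}$ is $(K,\theta^{1/4}V,\bc')$-regular for some $\bc'$ with $|\bc'-\bc|\le C_LV$.
\end{lem}

\begin{proof}
The numbers $\theta$ and $C_L$ are fixed below in terms of $L$. Suppose that the assertion fails along a sequence $\eta_N\to0$. We rescale as in the proof of Lemma \ref{lem:cacc} and set $\bv_N=\bw_N/\alpha_N$. We may assume that $\bv_N\rightharpoonup\bv$ in $L_2H^1$, that $\rho_N\rightharpoonup\bar\rho$, and that the centers of the small cylinders converge to a point $z'$. By \eqref{small},
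$$\bu_N\to0\ \text{ in }L_2H^1,\qquad y_N/\alpha_N\to0,\qquad 1/L\le\bar\rho\le L .$$
In particular $q_N/\alpha_N$, $\Pi_N/\alpha_N$, $\bff_N/\alpha_N$ and $\rho_N\bv_N\otimes\bu_N$ tend to zero in $L_1(Q_{3/4})$. The continuity equation shows that $\bar\rho$ does not depend on time.

By \eqref{mom}, \eqref{scaled} and the Aubin--Lions lemma, $\rho_N$ and $\rho_N\bv_N$ are compact in $L_2H^{-1}$ on $Q_{3/4}$. Hence $\rho_N\bv_N\to\bar\rho\bv$ and $\rho_N|\bv_N|^2\to\bar\rho|\bv|^2$ in distributions, and $\bar\rho\,\pd_t\bv=\CL\bv$ in $Q_{3/4}$. By Lemma \ref{lem:lin}, the vector $\mathbf a=\bv(z')$ satisfies $|\mathbf a|\le C(L)$ and $|\bv-\mathbf a|\le C(L)\theta$ in $Q_{3\theta}(z')$.

Let $b$ be smooth and nonnegative, with $b=1$ on $[0,1/(2L)]$ and $b=0$ on $[1/L,\infty)$. For a cut-off function $\varphi(x)$, the time average of $\int\varphi\,b(\rho_N)$ tends to zero by \eqref{small}. Its variation tends to zero by the renormalized equation. Therefore
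$$\sup_t|\{\rho_N(t)\le1/(2L)\}\cap B_{1/2}|\to0 .$$
This has two consequences. By \eqref{defect}, $|\bj_N|(Q_{1/2})=o(\alpha_N^2)$. By the bound in $L_2L_6$, the integral of $|\bv_N-\mathbf a|^2$ over $Q_{1/2}\cap\{\rho_N\le1/(2L)\}$ tends to zero. It follows that
\begin{equation}\label{strong}
\limsup_N\iint_{Q_{2\theta}(z')}(1+\rho_N)|\bv_N-\mathbf a|^2\le(1+2L)\iint_{Q_{3\theta}(z')}\bar\rho\,|\bv-\mathbf a|^2\le C(L)\theta^7 .
\end{equation}

We apply \eqref{cacc} with $\bc'=\bc_N+\alpha_N\mathbf a$ and a cut-off function of $Q_{3\theta/2}(z')$ in $Q_{2\theta}(z')$. Let $Q'$ be the small cylinder in the original variables. The choice $\iota=1$ and \eqref{strong} give
$$\fint_{Q'}\bigl(|\bu-\bc'|^2+(\theta s)^2|\nabla\bu|^2\bigr)+\frac{(\theta s)^2\fm(Q')}{|Q'|}\le\bigl(C(L)\theta^2+o(1)\bigr)V^2 .$$
The choice $\iota=0$ and the third condition in \eqref{small} give
$$\bigl\|\rho^\gamma+\rho|\bu-\bc'|^2\bigr\|_{\infty,1;Q'}\le C(L)(1+V^2)+o(1).$$
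The constants $C(L)$ do not depend on $\theta$ or $K$. We fix $\theta$ with $C(L)\theta^2\le\theta^{1/2}/2$ and take $C_L=C(L)+1$. Since also $\varpi(Q')\to0$, the conclusion holds for large $N$. This is a contradiction.
\end{proof}

\section{Estimate in a tube -- proof of Theorem \ref{thm:tube}}\label{sec:tube}

Put $r=R/100$ and $L=e^{\ell_*+3}$, and take $\theta$ and $C_L$ from Lemma \ref{lem:decay}. The sign $\lesssim$ hides constants that depend only on $\ell_*$, $\Lambda$ and $A$. We shall choose $\tau_0$ small, and then $R_0\le\tau_0^{1/2}$ small. By \eqref{h1},
\begin{equation}\label{move}
|X(t)-X(t')|\lesssim|t-t'|^{2/3},
\end{equation}
so the center moves only by $o(s)$ in a time of order $s^2$.

\subsection{The energy in the tube}

In this subsection, norms and averages are taken over $B_R(X(t))$, and cut-off functions depend on $(x-X(t))/R$. By Sobolev's inequality, $\|\bu-\dot X\|_6\lesssim Ra$.

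The renormalized equation gives $|\frac d{dt}\fint\varphi\,b(\rho)|\lesssim a\,\||b|+\rho|b'|\|_2$. For $b=\rho^2$ the right side is $\lesssim a^2$. For a bounded $b$ which equals one on $[0,1/L]$ and vanishes on $[e^{-\ell_*},\infty)$, it is $\lesssim a$. By \eqref{h1} and \eqref{h2} we obtain, for all $t\in J$,
\begin{equation}\label{rho2}
\int_{B_{3R/4}(X(t))}\rho^2\lesssim R^3,\qquad|\{\rho\le1/L\}\cap B_{3R/4}(X(t))|\lesssim\tau_0^{1/2}R^3 .
\end{equation}

Let $\varphi$ be the cube of a cut-off function of $B_{R/4}$ in $B_{R/2}$. Then $|\nabla\varphi|\lesssim\varphi^{2/3}/R$, and $\fint\varphi\rho\gtrsim1$ for small $\tau_0$. Define
$$\bc(t)=\frac{\fint\varphi\rho\bu}{\fint\varphi\rho},\qquad\bw=\bu-\bc(t),\qquad\CE(t)=\fint\varphi\Bigl(\frac12\rho|\bw|^2+P_0(\rho)\Bigr).$$
By \eqref{rho2}, $|\bc-\dot X|+\|\bw\|_6\lesssim Ra$. H\"older's inequality gives
$$\|\varphi^{2/3}\rho\bw\|_{3/2}\le\Bigl(\fint\varphi\rho|\bw|^2\Bigr)^{1/2}\Bigl(\fint\varphi\rho^3\Bigr)^{1/6}\lesssim1+\CE,\qquad\|\varphi^{1/3}\rho^\gamma\|_{6/5}\lesssim\CE^{1/3}a .$$
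The function $\bc$ is absolutely continuous and $\fint\varphi\rho\bw=0$. So we may use \eqref{leik} with $k=0$ as if $\bc$ were constant. In the sense of distributions in $t$,
$$\CE'\lesssim(1+\CE)a^2+R^{-4}\int_{{\rm supp}\,\varphi}|\bj| .$$
Cover the support of $\varphi$ by cylinders of radius $3R/5$ and duration at most $r^2$, with bounded overlap. By \eqref{defect}, \eqref{rho2} and \eqref{h1}, the last term has total mass $\lesssim1$.

There is a set of times of positive measure in $(t_0-R^2,t_0-R^2/2)$ at which $R^2a^2\le4\Lambda$. At these times $\CE\lesssim1$ by \eqref{h2}. Gronwall's inequality, and then \eqref{mom} tested with $\varphi$, give
\begin{equation}\label{E}
\CE\lesssim1,\qquad|\bc'|\lesssim a/R+Ra^2\qquad\text{for a.e.\ }t\in J,\ t>t_0-R^2/2 .
\end{equation}

\subsection{Parabolic cubes}

Put $s_k=\theta^kr$. A \emph{cube of generation $k$} is a cell $D$ of the grid in $(t_0,\infty)\times\BR^3$ with time step $s_k^2$ and space step $s_k$. The grids are nested. We consider only cubes that meet $\CT((t_0,t_1+r^2),r)$. Let $I_D$ be the time interval of $D$, let $(t_D,x_D)$ be its center, and put $D^m=Q_{ms_k}(t_D,x_D)$.

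The time intervals $I$ of generation $0$ are called \emph{windows}, and $I^*$ is the concentric interval of length $800r^2$. For a function $V(t)$ which is constant on windows, we put $V_D=\theta^{k/4}V(I)$, where $I\supset I_D$.

Let $D$ have generation $0$ and put $\bc_D=\bc(t_D)$. By \eqref{E}, the oscillation of $\bc$ on $I^*$ is $\lesssim(\int_{I^*}a^2)^{1/2}$. Also $|\bc_D|\lesssim1+\fint_{I^*}|\dot X|\lesssim r^{-2/3}$. Together with \eqref{rho2} and \eqref{E}, this shows that there are $C,K\lesssim1$ with the following property. If
\begin{equation}\label{Vrange}
C\int_{I^*}a^2\,dt\le V(I)^2\le C\Lambda+2,
\end{equation}
then $C_L(1+V^2)\le K$, the cylinders $D^{20}$ and $D^8$ are $(K,V_D,\bc_D)$-regular, and $D'^8$ is $(K,V_{D'},\bc_D)$-regular for each child $D'$ of $D$.

We fix these constants, take $\eta$ from Lemma \ref{lem:decay}, and set
$$V_{-1}(I)^2=C\int_{I^*}a^2\,dt+(8r/\eta)^2 .$$
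We shall only use functions $V$ with
\begin{equation}\label{Vadm}
V_{-1}^2\le V^2\le V_{-1}^2+1,\qquad\sum_IV(I)^2\lesssim1 .
\end{equation}
They satisfy \eqref{Vrange} for small $r$, and $\int V\,dt\lesssim r\tau_0^{1/2}$.

Cubes of generation $0$ are called \emph{good}. A cube $D$ with parent $\hat D$ is \emph{good for $V$} if $\hat D$ is good and a vector $\bc_D$ has been chosen such that $D^8$ is $(K,V_D,\bc_D)$-regular and $|\bc_D-\bc_{\hat D}|\le C_LV_{\hat D}$. All cubes of generation $1$ are good, and a good cube stays good if $V$ increases. For a good cube we write $\bw_D=\bu-\bc_D$. Summing over the ancestors, we obtain
\begin{equation}\label{cD}
|\bc_D|\lesssim r^{-2/3},\qquad|\bc_D-\dot X(t)|\le C_1(V(t)+ra(t))\quad\text{for a.e.\ }t\in I_D,
\end{equation}
with $C_1\lesssim1$. The conclusions of Lemma \ref{lem:cacc} hold on $D^4$, and in generation $0$ also on $D^{10}$.

\subsection{The effective viscous flux}

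Let $\chi$ be a cut-off function of $B_{6r}(X(t))$ in $B_{7r}(X(t))$, and set
$$\psi=\bar\nu^{-1}\Delta^{-1}\dv(\chi\rho\bu),\qquad\CC=\sum_{i,j}\bigl(u_i\CR_{ij}(\chi\rho u_j)-\CR_{ij}(\chi\rho u_iu_j)\bigr).$$
Multiply the momentum equation by $\chi$ and apply $\Delta^{-1}\dv$. We use the identity $\sum_{i,j}\CR_{ij}S_{ij}(\bv)=\bar\nu\dv\bv$ with $\bv=\chi(\bu-\dot X)$. For $t>t_0$ and $|x-X(t)|<5r$ this gives
\begin{equation}\label{psi}
\bar\nu D_t\psi=\bar\nu\dv\bu-\fp+\CC+g .
\end{equation}
The remainder $g$ collects the terms with derivatives of $\chi$. Their support is at distance at least $r$ from $x$. Hence
\begin{equation}\label{g}
|g|\le C\fint_{B_{7r}(X(t))}\Bigl(|\nabla\bu|+\frac{|\bu-\dot X|}r+|\fp|+\rho|\bu||\bu-\dot X|\Bigr)\le Ca^{3/2}.
\end{equation}
Here $C$ depends only on $A$. Indeed, the last term in the average contributes $\lesssim r^{-2/3}\,ra$, which is at most $a$ for small $r$.

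\begin{lem}\label{lem:split}
Let $D$ be a good cube of generation $k$, let $s=s_k$, and let $1/p=1/\gamma+1/6<1/2$. On $I_D\times B_{2s}(x_D)$ we have
$$|\psi|\lesssim r^{1/3}+\psi_D,\qquad|\CC|\lesssim r^{-2/3}V+\CC_D^1+\CC_D^2,$$
with nonnegative functions whose norms on this set satisfy
$$\|\psi_D\|_4\lesssim sV_D,\qquad\|\CC_D^1\|_{2,p}\lesssim(k+1)r^{-2/3}V_D,\qquad\|\CC_D^2\|_{1,3/2}\lesssim V_D^2 .$$
Moreover,
\begin{equation}\label{core}
\fint_D(1+|\nabla\bu|+\rho^\gamma)\one_{\{|\psi|>1\}}\lesssim s^{1/2}V_D^2 .
\end{equation}
\end{lem}

\begin{proof}
Let $D_0\supset\dots\supset D_k=D$ be the ancestors of $D$. Put $B^l=B_{4s_l}(x_{D_l})$ and $B^{-1}=B_{10r}(x_{D_0})$. The last ball contains the support of $\chi$. We split $\chi\rho\bu$ into its restrictions to $B^k$ and to the sets $B^{l-1}\setminus B^l$, $0\le l\le k$.

If $x\in B_{2s}(x_D)$ and $y\notin B^l$, then $|x-y|\ge2s_l$. By Lemma \ref{lem:cacc} and \eqref{cD}, for a.e.\ $t\in I_D$,
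$$\fint_{B^{l-1}}\rho|\bu|^2\lesssim r^{-4/3},\qquad\fint_{B^{l-1}}\rho|\bu-\bc_D|^2\lesssim V_{D_l}^2 .$$
So the $l$-th piece contributes $\lesssim s_lr^{-2/3}$ to $\psi$. Its contribution to $\CC(x)$ is
$$\lesssim\fint_{B^{l-1}}|\bu(x)-\bu(y)|\,\rho(y)|\bu(y)|\,dy\lesssim r^{-2/3}\bigl(|\bw_D(x)|+V_{D_l}\bigr).$$
We have $\sum_lV_{D_l}\lesssim V$, and we include the terms with $|\bw_D(x)|$ in $\CC_D^1$.

On $B^k$ we write $\rho\bu=\rho\bc_D+\rho\bw_D$. In the commutator we may replace $u_i$ by the $i$-th component of $\bw_D$. We use $\|\rho\|_{\infty,\gamma}\lesssim1$ and $\|\bw_D\|_{2,6}\lesssim V_D$. By the Calder\'on--Zygmund inequality, the part with $\rho\bc_D$ satisfies the bound for $\CC^1_D$, and the part with $\rho\bw_D$ satisfies the bound for $\CC_D^2$.

Since $\gamma>3$, the contribution of $\rho\bc_D$ to $\psi$ is $\lesssim sr^{-2/3}$. Let $\psi_D$ be the modulus of the contribution of $\rho\bw_D$. The Hardy--Littlewood--Sobolev inequality gives
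$$\|\psi_D\|_4\lesssim s\|\rho\bw_D\|_{4,12/7}\le s\|\rho\bw_D\|_{\infty,3/2}^{1/2}\|\rho\bw_D\|_2^{1/2}\lesssim sV_D=:\alpha .$$
For small $r$, the set $\{|\psi|>1\}$ therefore occupies a fraction $\lesssim\alpha^4$ of $D$. By H\"older's inequality and Lemma \ref{lem:cacc}, the left side of \eqref{core} is $\lesssim s^{-2}(\alpha^3+\alpha^4+\alpha^{5/2})\lesssim s^{1/2}V_D^2$.
\end{proof}

Let $\sT$ be smooth, with $\sT(y)=y$ for $|y|\le1$, $0\le\sT'\le1$ and $|\sT|\le2$. Define
$$z=\log\rho+\sT(\psi)\in[-\infty,\infty),\qquad\omega=e^{-\sT(\psi)} .$$
Let $H(t,z)$ be constant near $z=-\infty$, with $H-H_z$ and $e^{-z}H_z$ bounded. Then $\omega H$, as a function of $(\rho,\psi)$, has bounded first derivatives. By \eqref{psi}, $\psi$ belongs to $W^{1,1}$ in space-time, and $\nabla\psi\in L_2$. So we can mollify $\rho$, apply the chain rule and pass to the limit. We obtain
\begin{gather}
\pd_t(\omega H)+\dv(\omega H\bu)=\omega\bigl((H-H_z)\Theta+H_t\bigr),\label{ren}\\
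\Theta=(1-\sT'(\psi))\dv\bu+\bar\nu^{-1}\sT'(\psi)(\fp-\CC-g).\nonumber
\end{gather}
Note that $\fp\ge\rho^\gamma/2-C$ everywhere, and $\fp\le C$ where $z\le0$, with $C$ depending only on $A$. We combine this with \eqref{g} and Lemma \ref{lem:split}. There are $C_0$, depending only on $A$, and an enlarged $C_1\lesssim1$, such that on every good cube
\begin{equation}\label{Theta}
\begin{aligned}
-\Theta&\le C_0a^{3/2}+C_1r^{-2/3}V+C_1\Theta_D-(2\bar\nu)^{-1}\rho^\gamma\one_{\{|\psi|\le1\}},\\
\Theta&\le C_0a^{3/2}+C_1r^{-2/3}V+C_1\Theta_D\qquad\text{where }z\le0 .
\end{aligned}
\end{equation}
Here $\Theta_D=\CC_D^1+\CC_D^2+|\nabla\bu|\one_{\{|\psi|>1\}}$.

\subsection{The exceptional sets}

Put $\delta_j=s_j^{1/10}$ and $b=1+\min(\rho^\gamma,r^{-2})$. Let $j\ge0$, and suppose that $V_{-1}\le\dots\le V_{j-1}$ have been defined and satisfy \eqref{Vadm}. Set
\begin{align*}
G_j(t)&=2\sum_{i=0}^j\delta_i+\int_{t_0}^t\bigl(C_0a^{3/2}+C_1r^{-2/3}V_{j-1}\bigr),\\
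r_j(t)&=\frac{5r}8+\frac{s_j}8-C_1\int_{t_0}^t(V_{j-1}+ra).
\end{align*}
If $\tau_0$ and $R_0$ are small, then for all $j$
\begin{equation}\label{Gj}
G_j\le C_0\int_Ja^{3/2}+Cr^{1/10}\le1,\qquad r_j\ge r/2,
\end{equation}
with $C\lesssim1$. Let
$$\CT_j=\{t_0<t<t_1+s_j^2,\ |x-X(t)|<r_j(t)\},$$
and let $\CT_j'$ be the same tube with the radius $r_j(t)+s_j/8$. We define the exceptional set and its size by
$$E_j=\CT_j\cap\{|z|>\ell+G_j\},\qquad U_j=r^{-3}\Bigl(\sup_t\int b\,\one_{E_j}\,dx+\iint(1+\rho^\gamma)\,b\,\one_{E_j}\Bigr).$$
On $\CT_j\setminus E_j$ we have $1/L\le\rho\le L$. We also need the intermediate set
$$E_j'=\{|z|>\Gamma_j\},\qquad\Gamma_j=\ell+G_j-\delta_j .$$
For a cube $D$, let $\sigma_D$ be the essential supremum over $t\in I_D$ of the fraction of the spatial cube occupied by $E_j'$. Put $W_D=V_D/r$ and $\kappa=\min(1/6,1/3-1/\gamma)$.

\begin{lem}\label{lem:step}
Let $\CT_j'$ be covered, up to a null set, by finitely many disjoint cubes $D$ which are good for $V_{j-1}$ and satisfy
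\begin{equation}\label{W}
\fint_D(1+\rho^\gamma)\,b\,\one_{E_j'}\lesssim W_D^2 .
\end{equation}
Then, with $k$ denoting the generation of $D$,
$$U_j\lesssim\theta^{-j}r^{-3}\sum_D|D|\Bigl(\min\bigl(W_D^2\sigma_D^{1/3},W_D^{4/3}\bigr)+r^{1/5}W_D^2\bigl((k+1)\sigma_D^\kappa+\theta^{k/2}\bigr)\Bigr).$$
\end{lem}

\begin{proof}
Write $\Gamma=\Gamma_j$ and $\delta=\delta_j$. Let $\zeta$ be smooth and nondecreasing, with $\zeta=0$ on $(-\infty,0]$ and $\zeta=1$ on $[1,\infty)$. Let $h$ solve $h'(y)-h(y)=\min(e^{\gamma y},r^{-2})$ with $h(0)=1$. We use \eqref{ren} with $H=H^++H^-$, where
$$H^+=\zeta\Bigl(\frac{z-\Gamma}\delta\Bigr)h(z-\Gamma),\qquad H^-=\zeta\Bigl(\frac{-z-\Gamma}\delta\Bigr).$$
For $y\ge0$, $h(y)$ is comparable to $\min(e^{\gamma y},r^{-2+2/\gamma}e^y)$. Hence $H$ vanishes outside $E_j'$, $H\gtrsim b$ on $E_j$, and
\begin{equation}\label{Hb}
H\lesssim1+\rho^\gamma,\qquad H^2\lesssim(1+\rho^\gamma)\,b .
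\end{equation}

For $H^+$ we have $0\le H_z^+-H^+\le H_z^+$ and $H_t^+=-\Gamma'H_z^+$. Moreover, $H_z^+-H^+\lesssim\delta^{-1}b$, and $H_z^+-H^+\gtrsim b$ where $z\ge\Gamma+\delta$. For $H^-$ we have $0\le-H_z^-\lesssim\delta^{-1}$ and $H_t^-=\Gamma'H_z^-$. The first two terms on the right of \eqref{Theta} add up to $\Gamma'$. Therefore, on $D$,
$$(H-H_z)\Theta+H_t\le\Gamma'H+C\delta^{-1}b\,\one_{E_j'}\Theta_D-c\,\rho^\gamma b\,\one_{\{z\ge\Gamma+\delta,\ |\psi|\le1\}} .$$

We test with $\varphi=\zeta\bigl(1+8(r_j(t)-|x-X(t)|)/s_j\bigr)$. For $t<t_1+s_j^2$ it equals one on $\CT_j$ and vanishes outside $\CT_j'$. By \eqref{cD} and the choice of $r_j$, we have $D_t\varphi\le Cs_j^{-1}|\bw_D|$ on $D$. By \eqref{h2} and weak continuity in time, $|\log\rho(t_0)|\le\ell$ and $|\psi(t_0)|\lesssim r^{1/4}$. Thus $H=0$ at $t=t_0$ for small $r$.

We apply Gronwall's inequality, using $\int\Gamma'\le1$. It remains to account for the parts of $\iint(1+\rho^\gamma)b\,\one_{E_j}$ that the negative term does not control. Where $z<0$ we have $(1+\rho^\gamma)b\lesssim H$ on $E_j$. Where $|\psi|>1$ we use $b\le2r^{-2}$. We obtain $U_j\lesssim r^{-3}\sum_D\int_D\fe_D$, where
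$$\fe_D=s_j^{-1}|\bw_D|H+\delta^{-1}b\,\one_{E_j'}(\CC_D^1+\CC_D^2)+\delta^{-1}r^{-2}(1+|\nabla\bu|+\rho^\gamma)\one_{\{|\psi|>1\}} .$$

All norms below are taken over $D$. By \eqref{W} and \eqref{Hb}, $\|H\|_2+\|b\one_{E_j'}\|_2\lesssim W_D$ and $\|H\|_{\infty,1}\lesssim1$. So
$$\fint_Ds_j^{-1}|\bw_D|H\lesssim\theta^{-j}W_D\|H\|_{2,6/5}\lesssim\theta^{-j}W_D\min\bigl(W_D\sigma_D^{1/3},W_D^{1/3}\bigr).$$
Since $\|b\|_{\infty,1}\lesssim1$ and $b\le2r^{-2}$, we have $\|b\|_{\infty,6}\lesssim r^{-5/3}$. Lemma \ref{lem:split} and H\"older's inequality give
\begin{align*}
\fint_Db\,\one_{E_j'}\CC_D^1&\le\|\CC_D^1\|_{2,p}\,\|b\one_{E_j'}\|_2\,\sigma_D^{1/2-1/p}\lesssim(k+1)\,r^{1/3}W_D^2\sigma_D^\kappa,\\
\fint_Db\,\one_{E_j'}\CC_D^2&\le\|\CC_D^2\|_{1,3/2}\,\|b\|_{\infty,6}\,\sigma_D^{1/6}\lesssim r^{1/3}W_D^2\sigma_D^\kappa .
\end{align*}
By \eqref{core}, the average of the last term of $\fe_D$ is $\lesssim\delta^{-1}r^{1/2}\theta^{k/2}W_D^2$. Finally, $\delta^{-1}r^{1/3}\le\theta^{-j}r^{1/5}$.
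\end{proof}

\subsection{The iteration}

Let $\varepsilon_0>0$ be small and $\varepsilon_{j+1}=\varepsilon_j^{1+\kappa/50}$, with $\sum_j\varepsilon_j^{1/2}\le1$. We construct $V_j$ inductively and prove the following statement.
\begin{itemize}
\item[$(*)_j$] We have $U_j\le\varepsilon_j$, and all cubes of generation at most $j+1$ that meet $\CT_j'$ are good for $V_{j-1}$.
\end{itemize}
The number $\varepsilon_0$ will depend only on $\ell_*$, $\Lambda$ and $A$.

\emph{The first step.} The cubes of generation $0$ satisfy \eqref{W} by Lemma \ref{lem:cacc}. Also $r^{-3}\sum_D|D|W_D^2\lesssim\sum_IV_{-1}(I)^2\lesssim1$ and $r^{-3}\sum_D|D|\lesssim\tau_0$. Lemma \ref{lem:step} and H\"older's inequality give $U_0\lesssim\tau_0^{1/3}+r^{1/5}$. Thus $(*)_0$ holds if $\tau_0$ and $R_0$ are small in terms of $\varepsilon_0$.

\emph{The stopping rule.} Assume $(*)_j$ and define
$$n_j(I)=r^{-3}\int_{I^*}\!\int(1+\rho^\gamma)\,b\,\one_{E_j},\qquad V_j(I)^2=V_{j-1}(I)^2+\varepsilon_j^{-1/2}n_j(I).$$
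We have $n_j(I)\le\varepsilon_j$ and $\sum_In_j(I)\lesssim\varepsilon_j$. So $V=V_j$ satisfies \eqref{Vadm}, uniformly in $j$.

Consider the cubes of generation $k\ge j+1$ that meet $\CT_{j+1}'$. By \eqref{move} and $\theta\le1/100$, each of them satisfies $D^8\cap\{t>t_0\}\subset\CT_j$. We say that such a cube \emph{passes} if it is good for $V_j$ and
\begin{equation}\label{pass}
\fint_{D^8}\Bigl(\frac{V_j(I)^2}{r^2}+1+\rho^\gamma\Bigr)b\,\one_{E_j}\le\frac\eta KW_D^2,
\end{equation}
where $I$ is the window containing $I_D$.

On $D^8$ the set $\{\rho\notin[1/L,L]\}$ is contained in $E_j$; for $t<t_0$ it is empty by \eqref{h2}. Moreover,
$$1+\rho^\gamma\le b+r^2\rho^\gamma b,\qquad\min\bigl((8s_k)^2\rho^{2\gamma},\rho^\gamma\bigr)\le r^2\rho^\gamma b .$$
Hence \eqref{pass} implies the last two conditions in \eqref{small} for $D^8$. The first two follow from \eqref{cD} and the definition of $V_{-1}$. By Lemma \ref{lem:decay}, the children of a passing cube are good.

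Starting from generation $j+1$, we subdivide every cube that passes. A cube that is reached and does not pass is called \emph{stopped}. Stopped cubes are good.

The cylinders $D^8$ of one generation have bounded overlap. So the stopped cubes of generation $k$ in a window $I$ satisfy
\begin{equation}\label{stop}
r^{-3}\sum_D|D|W_D^2\lesssim V_j(I)^2U_j+n_j(I).
\end{equation}
The right side is $\lesssim\varepsilon_j^{1/2}V_j(I)^2$, while a single term on the left equals $\theta^{11k/2}V_j(I)^2$. Therefore stopped cubes occur only in generations with
\begin{equation}\label{late}
\theta^k\lesssim\varepsilon_j^{1/11}.
\end{equation}
If $\varepsilon_0$ is small, this forces $k\ge j+2$ for every $j$. So all cubes of generation $j+1$ pass, which proves the second part of $(*)_{j+1}$.

\emph{Sparseness at every time.} Let $D$ be a child of a passing cube. Let $k$ be its generation and $s=s_k$. We have $\Gamma_{j+1}\ge\ell+G_j+\delta_{j+1}$, and hence $E_{j+1}'\cap D\subset E_j$. So \eqref{pass} for the parent gives \eqref{W} with $j+1$ in place of $j$. It also gives $\fint_{D^8}\one_{E_j}\lesssim\theta^{k/2}$.

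Apply \eqref{ren} to the bounded function $\zeta\bigl((|z|-\ell-G_j)/\delta_{j+1}\bigr)$ on $I_D$, with a cut-off function of $B_s(x_D)$ in $B_{2s}(x_D)$. This function equals one on $E_{j+1}'$ and vanishes on $\CT_j\setminus E_j$. We bound the supremum in time by the average plus the variation:
$$\sigma_D\lesssim\theta^{k/2}+\fint_{I_D\times B_{2s}(x_D)}\Bigl(s|\bu|+\delta_{j+1}^{-1}s^2(|\Theta|+G_j')\Bigr).$$
By \eqref{cD}, the first term in the average contributes $\lesssim s^{1/3}$. By \eqref{g}, Lemma \ref{lem:split} and $\int_{I_D}a^{3/2}\lesssim s^{1/2}$, the average of $s^2(|\Theta|+G_j')$ is $\lesssim s^{1/2}$. Since $\delta_{j+1}\ge s^{1/10}$, we obtain
\begin{equation}\label{sigma}
\sigma_D\lesssim\theta^{k/3}.
\end{equation}

\emph{The superlinear estimate.} Fix a large $N$. We apply Lemma \ref{lem:step}, with $j+1$ in place of $j$, to the stopped cubes of generation less than $N$ together with all cubes reached in generation $N$. The latter satisfy $r^{-3}\sum|D|W_D^2\lesssim\theta^{N/2}$, so their contribution vanishes as $N\to\infty$.

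For the stopped cubes of each generation, the sum of \eqref{stop} over the windows is $\lesssim U_j$. By \eqref{late} and \eqref{sigma},
$$U_{j+1}\lesssim\theta^{-j}\,U_j\sum_{k:\ \theta^k\lesssim\varepsilon_j^{1/11}}(k+1)\theta^{\kappa k/3}\lesssim\theta^{-j}\varepsilon_j^{1+\kappa/44}.$$
If $\varepsilon_0$ is small, this gives $U_{j+1}\le\varepsilon_{j+1}$ for every $j$. The induction is complete.

\emph{Conclusion.} The tube $\CT_\infty=\CT((t_0,t_1),r/2)$ is contained in every $\CT_j$, and $U_j\to0$. By \eqref{Gj},
$$|z|\le\ell+C_0\int_Ja^{3/2}+Cr^{1/10}\qquad\text{a.e.\ in }\CT_\infty .$$
Every cube that meets $\CT_\infty$ is good for some $V_j\lesssim1$. We let the generation tend to infinity in Lemma \ref{lem:split} and in \eqref{cD}. This gives $|\psi|\lesssim r^{1/3}$ and $|\bu|\lesssim r^{-2/3}$ a.e.\ in $\CT_\infty$. Hence \eqref{concl} holds if $R_0$ is small.

Finally, a cylinder $Q_s$ with center in $\CT_\infty$ and $s_{k+1}<s\le s_k$ lies in $D^8$ for a good cube $D$ of generation $k$. So $\fint_{Q_s}|\bu-\bc_D|^2\lesssim\theta^{k/2}\lesssim(s/R)^{1/2}$. This completes the proof of Theorem \ref{thm:tube}.

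\end{document}
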